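\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\E}{\mathbb E}\newcommand{\Pp}{\mathbb P}\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\den}{den}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}

\title[The exponential law for spacings of $\MakeLowercase{n}^{\MakeLowercase{d}}\alpha$]{The exponential law for spacings between the fractional parts of $\boldsymbol{n^d\alpha}$}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
Let $d\ge2$. Assuming Vojta's conjecture for rational points, we prove that the spacing statistics of $n^d\alpha \bmod 1$, $1\le n\le N$, converge in measure to those of a Poisson process. In particular, for almost every $\alpha$ the spacings are exponentially distributed along a subsequence. The main step is an unconditional inverse theorem.
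\end{abstract}
\subjclass[2020]{Primary 11K06. Secondary 11J71, 11J97, 60G55.}
\keywords{Fractional parts, local spacings, line processes, Vojta's conjecture, nilmanifolds.}
\maketitle

\section{Introduction}

Let $d\ge2$ be an integer. For a typical real number $\alpha$, the fractional parts of $n^d\alpha$ are expected to be spaced like independent random points. When $d=2$ this is a case of the Berry--Tabor conjecture on integrable systems \cite{BT77}. For general $d$ it was conjectured by Rudnick and Sarnak \cite{RS98}, who showed that the pair correlation is Poissonian for almost all $\alpha$.

More is now known about correlations of a fixed order. Hille \cite{H26} determined the pair correlation of $n^2\alpha$ for every $\alpha$ of irrationality exponent less than three, and Technau and Walker \cite{TW20} treated its triple correlation at long range. Lutsko, Rome and Technau \cite{LRT26} proved that the $m$-level correlation of $n^d\alpha$ is Poissonian for almost all $\alpha$ when $d>(2m)^{4m}$.

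The spacing distribution, however, involves correlations of all orders. The exponential law has been obtained only along subsequences, and only for $\alpha$ very close to rationals. This was done for $d=2$ by Rudnick, Sarnak and Zaharescu \cite{RSZ01} and Zaharescu \cite{Z03}, and for all $d$ by Fassina, Kim and Zaharescu \cite{FKZ20}. These $\alpha$ form a null set. For typical $\alpha$ the method of moments breaks down, because the means of the high correlations diverge (see \cite{RS98}). We know of no earlier result, conditional or not, that gives the exponential law for a fixed $d$ on a set of positive measure.

For irrational $\alpha$, let $\Delta_i$, $i\in\Z/N\Z$, be the consecutive spacings of the points $n^d\alpha\bmod1$, $1\le n\le N$. For $\mathbf s=(s_1,\dots,s_k)$ with all $s_j>0$, put
\[
E_N(\alpha,\mathbf s)=\frac1N\,\#\{i: N\Delta_{i+1}>s_1,\ \dots,\ N\Delta_{i+k}>s_k\}.
\]
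We say that the spacings are {\bf Poissonian in measure} if, for every $k$ and $\mathbf s$,
\[
\lim_{N\to\infty}\int_0^1\big|E_N(\alpha,\mathbf s)-e^{-s_1-\dots-s_k}\big|\,d\alpha=0 .
\]

\begin{theorem}\label{main}
Assume Vojta's conjecture for rational points (Conjecture \ref{vojta}). Then for every $d\ge2$ the spacings of $n^d\alpha\bmod1$ are Poissonian in measure. Consequently, every sequence $N_j\to\infty$ has a subsequence along which $E_N(\alpha,\mathbf s)\to e^{-s_1-\dots-s_k}$ for almost every $\alpha$, and for all $d$, $k$ and $\mathbf s$.
\end{theorem}

The conjecture is needed only to exclude the second alternative in the following unconditional theorem. For $\theta=(\alpha,t)\in[0,1]^2$ and parameters $N,Q,C$, let
\[
\mathcal P(\theta)=\{(n,m)\in\Z^2: 1\le n\le N,\ |Q(\alpha n^d+t)-m|\le CQ/N\}.
\]
On average this set has $2CQ$ elements.

\begin{theorem}\label{inverse}
Let $d\ge2$. At least one of the following holds.
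\begin{enumerate}
\item The spacings of $n^d\alpha\bmod1$ are Poissonian in measure.
\item There are a prime $r$, a constant $C$ and infinitely many $N$ with the following property. Let $Q\ge C$ be a power of $r$, and let $\Theta_0\subset[0,1]^2$ have measure at least $1-1/C$. Then there are $\mathcal T\subset(\Z/Q\Z)^2$ with $\#\mathcal T\le CQ$, and $\Theta\subset\Theta_0$ of measure at least $Q^{-C}$, such that $\mathcal P(\theta)$ meets at least $Q/C$ classes of $\mathcal T$ for every $\theta\in\Theta$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} is conditional and ineffective, and it does not give almost everywhere convergence along all $N$. Some recent preprints, such as \cite{A26,B26}, apply Vojta's inequality or quote a form of it as established. We have not verified any proof of it, and we treat it as a hypothesis.

In Sections \ref{sline} and \ref{spat} we show that a non-Poisson limit has a part with only polynomially many patterns in a large window. Section \ref{sinv} carries this from bounded windows to windows of any size. In Sections \ref{svojta} and \ref{sconv}, Vojta's conjecture forces two parameters with a common pattern to be related by an algebraic map with nearly integral derivatives, and equidistribution on a nilmanifold shows that this is too rare.

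Several ideas are borrowed. Lemma \ref{second} is a form of Davidson's second order theory of line processes \cite{D74}. The obstruction to be excluded is modelled on Kallenberg's lattice example \cite{K77}, which does occur for $d=1$. Proposition \ref{isol} was suggested by the rank bounds for design matrices in \cite{BDWY11}. Section \ref{sinv} uses minimal dense subgraphs in the manner of Mader \cite{M72}, and conditioning to remove correlations as in \cite{RT12}. Fibre powers are used as in \cite{CHM97}, and logarithmic top forms are combined with Vojta's inequality in \cite{A26}.

\section{A line process in the plane}\label{sline}

For $\theta=(\alpha,t)$ uniform in $\R^2/\Z^2$, let $\omega_\theta$ be the counting measure of the points
\[
(u,y)=\big((n/N)^d,\ N(\alpha n^d+t-m)\big),\qquad 1\le n\le N,\ m\in\Z .
\]
Let $\m$ be the measure $d^{-1}u^{1/d-1}du\,dy$ on $[0,1]\times\R$.

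\begin{lemma}\label{gaps}
If $\omega_\theta$ converges in law to the Poisson process of intensity $\m$, then the spacings are Poissonian in measure.
\end{lemma}
\begin{proof}
Let $Y_T(\theta)$ count the heights $y\in[0,T]$ that are followed by gaps exceeding $s_1,\dots,s_k$. Then $Y_T\le T/s_1+1$ and $\int Y_T\,dt=TE_N(\alpha,\mathbf s)$. So the integral in question is at most $\E|Y_T/T-e^{-s_1-\dots-s_k}|$. Let $N\to\infty$ and then $T\to\infty$.
\end{proof}

Until the end of Section \ref{sinv} we assume that the hypothesis of Lemma \ref{gaps} fails. Then there are $I=[u_0,1]$ with $u_0>0$, and a sequence of $N$, along which the restriction of $\omega_\theta$ to $I\times\R$ converges to a non-Poisson process $\omega$. The variables $\alpha n^d+t \bmod 1$ are pairwise independent. Hence $\omega$ has intensity $\m$, and its second factorial moment measure is at most $\m\times\m$.

Let $v=(a,c)\in\R^2$ act by $v(u,y)=(u,y+au+c)$. Translating $\theta$ by $(aN^{-d-1},cN^{-1})$ shows that $\omega$ is stationary for this action. We associate to $(u,y)$ the line $y+au+c=0$ in the $v$-plane, and call $u$ its direction. We write $B_L$ for the disc $|v|\le L$.

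Fix a compactly supported Lipschitz function $\phi:I\times\R\to[0,\frac12]$ such that $\E\prod_{P\in\omega}(1-\phi(P))$ differs from $z_0=e^{-\m(\phi)}$. For a measure $\xi$ on $I\times\R$ put
\[
G(J)=\int_{J\times\R}\phi\,d\xi,\qquad F=G(I),\qquad g(u)=G(\{u\}).
\]
Write $\xi\preceq\xi'$ if $\E\Psi(\xi(f_1),\dots,\xi(f_k))\le\E\Psi(\xi'(f_1),\dots,\xi'(f_k))$ for all convex $\Psi$ and all bounded $f_i$ of compact support. If $\xi\preceq\omega$, then $\E\xi=\m$ and $\Var\xi(f)\le\m(f^2)$ for $f\ge0$. Applying the convex function $(x-1)_+$ to thin vertical rectangles also gives
\begin{equation}\label{mass}
\xi(\{u\}\times\R)\le1\quad\text{for all }u .
\end{equation}
Thus the ergodic components of a stationary $\xi\preceq\omega$ are {\em admissible}: they have intensity $\m$ and locally finite second moments, and they satisfy \eqref{mass}.

Let $\xi_1,\xi_2,\dots$ be admissible random measures on one ergodic $\R^2$-system $(\Omega,\Pp)$, with associated $F_i,g_i$. Let $\mathcal W$ be the set of pairs $(\varpi,u)$ such that $\varpi\in\Omega$ and some $\xi_i$ charges $\{u\}\times\R$. We give it the product of $\Pp$ and counting measure. The symbols $\int f$, $\|f\|_1$ and $\|f\|=\|f\|_2$ refer to $\mathcal W$. A {\em line function} is a function $f$ on $\mathcal W$ with $|f|\ll g_1+\dots+g_k$ for some $k$, and $f(v\varpi,u)=f(\varpi,u)$ whenever $au+c=0$. Put $S_f=\sum_uf(\cdot,u)$.

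\begin{lemma}\label{second}
For line functions $f,f'$,
\[
\E\sum_{u\ne u'}f(u)f'(u')=\int f\int f',\qquad\text{so that}\quad \Cov(S_f,S_{f'})=\int ff'.
\]
Moreover $F_i=\m(\phi)+S_{g_i}-\int g_i$.
\end{lemma}
\begin{proof}
Given $u\ne u'$, any $v$ is the sum of a translation along the direction $u$ and one along $u'$. The measure on triples $(\varpi,u,u')$ is invariant, and the action fixes $u,u'$. So $\E\sum_{u\ne u'}f(\varpi,u)f'(v\varpi,u')$ does not depend on $v$. Average over $B_R$ and use the mean ergodic theorem; the terms $u=u'$ contribute $O(1/R)$ by \eqref{mass}. The same argument shows that the part of $\xi_i$ which charges no single direction has zero variance.
\end{proof}

Define
\[
Z=e^{-F}\prod_ue^{g(u)}(1-g(u)),\qquad \Phi(\xi)=\pm\E Z-\lambda_0\,\E\sum_ug(u)^{3/2},
\]
with the sign and $\lambda_0>0$ chosen so that $\Phi(\omega)>\pm z_0$. An admissible ergodic $\xi$ is {\em extremal} if $\Phi(\xi')\le\Phi(\xi)$ for every stationary $\xi'\preceq\xi$.

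\begin{lemma}\label{extremal}
There is a stationary $\xi^*\preceq\omega$ whose ergodic components are, with positive probability, extremal and such that $\|g\|>0$.
\end{lemma}
\begin{proof}
The stationary laws $\xi\preceq\omega$ form a compact set. Divide $I$ into $n$ equal intervals $I_s$. Lemma \ref{second}, applied in each ergodic component, gives $\sum_s\E\big(G(I_s)^2-\sum_{u\in I_s}g(u)^2\big)\ll1/n$. If $\chi$ is bounded and $\frac12$-H\"older with $\chi(0)=0$, it follows that
\[
\E\Big|\sum_sG(I_s)\chi(G(I_s))-\sum_ug\,\chi(g)\Big|\ll\E\sum_s\int_{I_s}\big(G(I_s)-g(u)\big)^{1/2}G(du)\ll n^{-1/2}.
\]
Hence $\Phi$ is a uniform limit of continuous functions of the law, and has a maximizer $\xi^*$. Since $\Phi$ is affine in the law, almost every component is extremal: otherwise a measurable choice of improvements would increase $\Phi$. Components with $g=0$ have $\Phi=\pm z_0$, so not all are of this kind.
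\end{proof}

\begin{proposition}\label{isol}
Let $\xi_1,\xi_2,\dots$ have the same extremal law and live on one ergodic system. There is $\delta>0$, depending only on $\phi$, $\lambda_0$ and the modulus of uniform integrability of $F_1^2$, such that if $\|g_i-g_j\|=\rho\le\delta$ for all $i\ne j$, then $\rho=0$.
\end{proposition}
\begin{proof}
Along a subsequence, $\xi_i(f)$ converges weakly in $L^2$ for every test function $f$. The limit is a stationary random measure $\bar\xi$, and $\bar\xi\preceq\xi_1$ by Mazur's lemma. Adjoin it to the list. By Lemma \ref{second}, $g_i\to\bar g$ weakly. Write $g=g_i$ and $D=g-\bar g$, so that $\|D\|=\rho/\sqrt2$. Below, $o(1)$ refers to $i\to\infty$. Put $\Gamma=\int D^2(g+\bar g)^{-1/2}\ge\|D\|^2$. Since $\bar g^{1/2}\in L^2$, Taylor's formula gives
\[
\int g^{3/2}-\int\bar g^{3/2}\ge\Gamma/4+o(1).
\]
For a line function $0\le h\le\frac12$ put $Z(h)=z_0e^{\int h}\prod(1-h)$, and let $\bar Z=Z(\bar g)$. This agrees with the earlier definition. By extremality it suffices to prove
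\begin{equation}\label{goal}
|\E Z(g)-\E\bar Z|\le\lambda_0\Gamma/8+o(1).
\end{equation}
Write $\tilde f=f/(1-\bar g)$ and $\Lambda(f)=\E\,\bar Z\big(\int f-S_{\tilde f}\big)$. By Lemma \ref{second}, $|\Lambda(f)|\ll\|f\|$, so $\Lambda(D)=o(1)$. For small $\varepsilon>0$ split $D=D_1+D_2+D_3$, where $D_1$ is the part on $\{\bar g\ge\varepsilon\}$ and $D_2$ is the part on $\{\bar g<\varepsilon,\ g\ge2\varepsilon\}$. Put $D'=D_1+D_2$ and $g'=\bar g+D'$.

We first remove $D_3$. Lemma \ref{second} shows that $X=\log(Z(g)/Z(g'))$ has $L^2$ norm $O(\|D_3\|)$, and likewise that $Z(g')-\bar Z$ has $L^2$ norm $O(\|D\|)$. Also $Z(g)=Z(g')(1+X)+O(X^2)$ and $\E\bar ZX=\Lambda(D_3)+O(\|D_3\|^2)$. As $\|D_3\|^2\le\sqrt{3\varepsilon}\,\Gamma$,
\begin{equation}\label{light}
\E Z(g)-\E Z(g')=\Lambda(D_3)+O(\varepsilon^{1/4}\Gamma).
\end{equation}
Fix $\varepsilon$ so that this error is at most $\lambda_0\Gamma/16$. From now on constants may depend on $\varepsilon$.

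We have $\|D_1\|_1\ll\|D\|$, $\int D_1=o(1)$ and $\|D_2\|_1\ll\|D\|^2$. Let $e_j(f)$ be the $j$-th elementary symmetric function of the values $f(u)$. Expanding the product,
\[
\bar Z\prod(1-\tilde D')=\bar Z\big(1-S_{\tilde D'}+e_2(\tilde D')\big)+O(R),\qquad R=e_2(|D'|)\min(1,S_{|D'|}).
\]
On the space of triples $(\varpi,u,u')$ with $u\neq u'$, Lemma \ref{second} gives $\langle f\otimes f,f'\otimes f'\rangle=(\int ff')^2$. Hence $\tilde D_1\otimes\tilde D_1\to0$ weakly. These functions are supported on a fixed set of finite measure, so $\E\bar Ze_2(\tilde D_1)=o(1)$. The pairs involving $D_2$ contribute $O(\|D\|^3)$.

To bound $R$, let $K$ be large, and let $D_0$ be the part of $D_1$ where $|D|\le K\|D\|$. Then $\|D'-D_0\|_1\ll(K^{-1}+\delta)\|D\|$. At most $\bar F/\varepsilon$ directions have $\bar g\ge\varepsilon$. Therefore
\[
\E R\ll\Big(K^{-1}+\delta+K^2\,\E\big[\bar F^2\min(1,S_{|D'|})\big]\Big)\|D\|^2 .
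\]
The last expectation tends to zero with $\delta$, because $\E S_{|D'|}\ll\delta$ and $\bar\xi\preceq\xi_1$. Choosing $K$ and then $\delta$, we get
\[
|\E Z(g')-\E\bar Z-\Lambda(D')|\le\lambda_0\|D\|^2/16+o(1).
\]
Together with \eqref{light} this proves \eqref{goal}.
\end{proof}

\section{Counting patterns}\label{spat}

For an integer $\ell$, cut $I\times[-3\ell,3\ell)$ into {\em cells} by the grid $\ell^{-1}\Z\times\Z$. A {\em list} is a union of at most $\ell$ cells. This section is devoted to the following statement.

\begin{proposition}\label{lists}
There is $\kappa>0$ such that, for every $\kappa'>0$, there are arbitrarily large $\ell$ and families $\mathcal L$ of lists with these properties.
\begin{enumerate}
\item With probability at least $\kappa$, some $\Lambda\in\mathcal L$ has $\omega(\Lambda)\ge\kappa\ell$.
\item With probability at least $1-\kappa'$, at most $\ell^{1/5}$ lists $\Lambda\in\mathcal L$ have $\omega(\Lambda)\ge\kappa'\ell$.
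\end{enumerate}
\end{proposition}

Mark each point of a measure $\xi$ by the {\em profile} of its direction, namely the function $s\mapsto\int\phi(u,y+s)\,\xi(\{u\}\times dy)$ in $C_0(\R)$. By Lemma \ref{extremal}, the ergodic theorem and the theorems of Egorov and Lusin, there are a set $\mathcal X$ of realizations of $\xi^*$, of positive probability, and a compact set $\mathcal E$ of extremal laws of marked measures, as follows. Uniformly for $\xi\in\mathcal X$, the law of $v\xi$, with $v$ uniform in $B_L$, tends to an element of $\mathcal E$ as $L\to\infty$. The second moments of the masses of the sets $I\times[-T,T]$ converge as well, and are continuous on $\mathcal E$. Finally $\|g\|\gg1$ on $\mathcal E$. In particular a single $\delta$ serves in Proposition \ref{isol} for all of $\mathcal E$.

Suppose that $L\to\infty$ and that $\xi_1,\xi_2,\ldots\in\mathcal X$ depend on $L$. Along a subsequence, $(v/L,v\xi_1,v\xi_2,\dots)$ converges in law. We call this {\em the limit}. It is stationary, its first coordinate $z$ is invariant, and the squares of local masses are uniformly integrable along the sequence. For $P=(u,y)$ put
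\[
c(P,v)=\min\Big(1,\int_{|u'-u|\le K/L}\phi(vP')\,\xi_2(dP')\Big),\qquad w(v)=\int\phi(vP)c(P,v)\,\xi_1(dP).
\]

\begin{lemma}\label{parallel}
Let $K\to\infty$ with $K=o(L)$. Apart from a negligible mass, the pairs of points of $v\xi_1$ and $v\xi_2$ at bounded height whose directions agree in the limit satisfy $|u-u'|\le K/L$. In particular $w$ converges, jointly with the $v\xi_i$, to $\sum_ug_1(u)g_2(u)$.
\end{lemma}
\begin{proof}
Consider pairs with $K/L<|u-u'|\le\vartheta$, and those $v\in B_L$ at which both heights are at most $T$ in absolute value. Fix a large $T'$. Sliding $v$ along the first line produces $\gg T'/T$ disjoint translates of this set inside $B_{2L}$, on which the heights are at most $T$ and $T'$. As $L\to\infty$ and then $\vartheta\to0$, the mean mass of pairs of the latter kind is $O(T)$, by \eqref{mass}. So the mean mass of the original pairs is $O(T^2/T')$, and $T'$ is arbitrary.
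\end{proof}

Let $d_L(\xi,\xi')^2$ be the mean of $(F_{v\xi}-F_{v\xi'})^2$ over $v\in B_L$.

\begin{lemma}\label{packing}
For every small $\delta_1>0$ there is $k$ such that, for all large $L$, no $k$ elements of $\mathcal X$ have all their mutual distances $d_L$ in $[\delta_1/2,2\delta_1]$.
\end{lemma}
\begin{proof}
Suppose not. By compactness and Ramsey's theorem we may pass to a limit in which all $\xi_i$ have the same law, and the measures $(F_{v\xi_i}-F_{v\xi_j})^2dz$, $v=Lz$, have the same weak limit for all $i\ne j$. Let $m_{ij}$ be the conditional expectation of $(F_i-F_j)^2$ on the invariant sets. In each ergodic component $m_{ij}=\|g_i-g_j\|^2$.

{\bf Step 1: $m_{12}$ is a function of $z$.}
Let $\epsilon_L\to0$, and take $K\to\infty$ with $K\epsilon_L\to0$. Divide $I$ into $n$ equal intervals $I_s$, and split $w=\sum w_s$ accordingly. Let $|h|\le\epsilon_LL$, and let $P,P^*$ have directions in non-adjacent intervals $I_s,I_t$. Write $h=h_1+h_2$, where $h_1$ fixes $P$ and $h_2$ fixes $P^*$. These shifts move the points counted by $c(P,\cdot)$ and $c(P^*,\cdot)$ by $O(nK\epsilon_L)=o(1)$. Substituting $v-h_1$ for $v$ in the term of the pair $P,P^*$, we obtain
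\[
\int_{B_L}w_s(v)w_t(v+h)\,dv=\int_{B_L}w_s(v)w_t(v)\,dv+o(L^2).
\]
Let $A_R$ denote averaging over $v+B_R$. In the mean square of $A_Rw(v+h)-A_Rw(v)$, the non-adjacent pairs $s,t$ therefore cancel. Since $w_s\le G(I_s)$, the remaining pairs contribute $O(1/n)$ once $R$ is large. The sequence $\epsilon_L$ was arbitrary, so for small fixed $\epsilon$ the function $A_Rw$ is close in mean to its averages over discs of radius $\epsilon L$. By Lemma \ref{parallel}, the conditional expectation of $\sum g_1g_2$ is a function of $z$, and hence so is $m_{12}$.

It follows that all the $m_{ij}$ equal one function $m$. By Proposition \ref{isol}, almost surely $m=0$ or $m\ge\delta^2$. Also $m\ll1$ and $\delta_1^2/4\le\E m\le4\delta_1^2$.

{\bf Step 2: $\Pp(m\ge\delta^2)\ll\delta_1^4$,} with a constant independent of $\delta_1$. This is a contradiction when $\delta_1$ is small.

Put $\beta=\delta^2/(32\m(\phi))$ and let $K\to\infty$ slowly. A {\em partner} of a point $P=(u,y)$ of $\xi_1$ is a direction $u'$, with $|u'-u|\le K/L$, whose $\xi_2$-profile reaches $\beta$ within distance $K$ of the chord that the line of $P$ cuts from $B_L$. Two partners would merge in the limit, contrary to the convergence of the marks. So after discarding a negligible mass, each $P$ has at most one. For $v$ on the chord, let $e(v)$ be the uniform distance at $v$ between the profiles of $P$ and its partner, with $e=\infty$ if there is none. Call $P$ {\em bad} if its profile exceeds $8\beta$ somewhere, and $e(v)>3\beta$ for some $v$.

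The two profiles drift apart linearly, so $e(v_1+v_2-v_3)\le e(v_1)+e(v_2)+e(v_3)$. Hence a bad point has $e>\beta$ on at least a quarter of its chord. By Lemma \ref{parallel}, at such $v$ the limiting profiles of $\xi_1$ and $\xi_2$ in the direction $u$ are at uniform distance at least $\beta$. Profiles are Lipschitz, so by \eqref{mass} and stationarity these directions carry mean $G_1$-mass $O(\E m)$. Give $P$ the weight $\int\phi(u,y)\,dy$. Then the bad points with chord longer than $\vartheta L$ have total weight $O(\delta_1^2L/\vartheta)$. The integral $\int\phi(vP)\phi(vP^*)\,dv$ is the product of the two weights divided by $|u-u^*|$. So the pairs of such points with $|u-u^*|\ge\vartheta$ have mean $G_1\times G_1$-mass $O(\delta_1^4/\vartheta^3)$.

On the other hand, a component with $m\ge\delta^2$ has $\int g_1(g_1-g_2)\ge\delta^2/2$. Points that are not bad have $g_1-g_2\le8\beta$. So the atoms coming from bad points have mean $G_1$-mass at least $\delta^2/2$. Chords through a given $z$ that are shorter than $\vartheta L$ account for $O(\vartheta)$. By Lemma \ref{second}, the pairs just considered have mean mass at least $\delta^4/4-O(\vartheta)$ in this component. Fixing a small $\vartheta$ completes the proof.
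\end{proof}

\begin{proof}[Proof of Proposition \ref{lists}]
Take $\delta_1$ as above, smaller than $\min_{\mathcal E}\|g\|$. For some $c>0$ and all $L\ge L_0$ we have $d_{(1+c)L}\le d_L+\delta_1$ on $\mathcal X$. Shrink $\mathcal X$ so that its $d_{L_0}$-diameter is at most $\delta_1$. By Lemma \ref{packing} and induction, $\mathcal X$ is a union of $L^{O(1)}$ sets of $d_L$-diameter at most $\delta_1$.

Let $\xi_1,\xi_2$ lie in one of these sets. In any limit $\E\sum g_1g_2\gg1$. By Lemma \ref{parallel}, there is a fixed $K$ such that $w$ has mean $\gg1$ for all large $L$. Thus $\xi_1$ gives mass $\gg L$ to the points $P$ with $|y|\le2L$ whose neighbourhood of size $O(1/L)\times O(1)$ has $\xi_2$-mass $\gg1$. These points lie in $O(L)$ cells determined by $\xi_2$. We conclude that for every large $\ell$ there is a family of $\ell^{O(1)}$ lists with $\E\max_\Lambda\xi^*(\Lambda)\gg\ell$. The maximum is convex, so $\E\max_\Lambda\omega(\Lambda)\gg\ell$. Its second moment is $O(\ell^2)$, so (1) holds for this family with some fixed $\kappa$.

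Let $n(\ell,\kappa)$ be the least size of a family satisfying (1), and put $a(\kappa)=\liminf_\ell\log n(\ell,\kappa)/\log\ell$. This is nonnegative, nondecreasing, and finite for small $\kappa$. Fix $\kappa$ with $a(\kappa)<a(0+)+\frac1{10}$. For infinitely many $\ell$ there is a family satisfying (1) of size at most $\ell^{a(0+)+1/10}$. If (2) fails for it, a random subfamily of density about $\ell^{-1/5}$ shows that $n(\ell,\kappa'/2)\le2\ell^{a(0+)-1/10}$. This can happen for only finitely many $\ell$.
\end{proof}

\section{An inverse theorem}\label{sinv}

In this section we prove Theorem \ref{inverse}. Starting from $\kappa$, we choose constants in the order
\[
\lambda;\quad \eta,\ r;\quad k_0;\quad \kappa';\quad \ell,\ \mathcal L;\quad k_1 .
\]
Each is small or large in terms of the earlier ones. Here $r>d$ is prime, $\ell$ and $\mathcal L$ come from Proposition \ref{lists}, and $r^{k_1}\ge\ell$. Then $N$ is taken large in our sequence. Implied constants depend only on $d,I,\kappa$ unless indicated.

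We call the elements $b\in\R^2/\Z^2$ {\em locations}. The points at $b$ are those of $\omega_b$ in $I\times[-3\ell,3\ell)$ with $r\nmid n$. Let $X_\gamma(b)$ count the points in the cell $\gamma$, and $X_{k,w}(b)$ those with $n^d\equiv w\pmod{r^k}$. A location is {\em regular} if it has at most $7\ell$ points, every $X_{1,w}\le7d\ell/r$, $\sum_\gamma X_\gamma(X_\gamma-1)\le\sqrt\ell$, and at most $\ell^{1/5}$ lists contain $\kappa'\ell$ or more of its points. It is {\em active} if in addition some list contains at least $\kappa\ell/2$ of its points. We then choose one such list, and call its points {\em marked}. A location is active with probability at least $3\kappa/4$.

A {\em box} of level $j$ is a set $\theta+(Q^{-1}\Z/\Z)^2$ with $Q=r^j$ and a chosen base point $\theta=(\alpha,t)\in\R^2$. Its {\em lines} are the pairs $(n,m)$, with $n$ as above, for which $y=N(\alpha n^d+t-m/Q)$ lies in $[-3\ell,3\ell)$. The line passes through $\theta+(a,c)/Q$ if $an^d+c+m\equiv0\pmod Q$. The lines through $b$ are then exactly the points at $b$. The {\em label} of a line consists of its cell and the residues of $n^d$ and $m$ modulo $Q$. Two lines whose values of $n^d$ differ modulo $r^k$ meet in fewer than $r^k$ locations, and exactly once if $k=1$.

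Let $A_k$ denote averaging over the box of level $k$. Pairwise independence gives, for $k\in\{0,1,k_0,k_1\}$,
\begin{equation}\label{stats}
\E\sum_wX_{k,w}^2\ll\ell+\frac{\ell^2}{r^{k}},\qquad \E\sum_\gamma(A_kX_\gamma)^2\ll1+\frac{\ell}{r^{k}},\qquad \Pp(\text{irregular})\ll\kappa'.
\end{equation}
A box of level at least $k_1$ is {\em typical} if \eqref{stats} holds for the averages over the box, with larger constants. By Doob's inequality we can choose these constants so that a location lies in some atypical box with probability at most $\kappa/4$. A location is {\em good} if it is active and lies in no atypical box.

For a set $M$ of lines and a set $E$ of good locations in a box, put $|M|=\#M/(\ell Q)$ and $|E|=\#E/Q^2$. Let $i(M,E)$ and $e(M,E)$ be the numbers of incidences and of marked incidences, divided by $\ell Q^2$. Put
\[
\Psi(M,E)=e(M,E)-\lambda\big(i(M,E)+|M|+|E|\big).
\]
A {\em cluster} is a pair with $\Psi>0$ that is minimal under inclusion. The value of $\Psi$ is the mean of its values on the $r^2$ sub-boxes of the level below. Hence every cluster of level $j>k_1$ contains one of level $j-1$.

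\begin{lemma}\label{cluster}
Let $(M,E)$ be a cluster, with $M=M'\sqcup M''$ and $E=E'\sqcup E''$. Then
\begin{align}
&e(M',E)\ge\lambda|M'|,\qquad |M|\ge\lambda^2/2,\label{c1}\\
&e(M',E'')+e(M'',E')\ge\lambda\big(|M'||E''|+|M''||E'|\big)-O(r^{-1/2}),\label{c2}\\
&i(M',E')^2\le|E'|\big(|M'|^2+7d\,i(M',E')/r\big).\label{c3}
\end{align}
\end{lemma}
\begin{proof}
Counting pairs of lines through the locations of $E'$ gives \eqref{c3}. Counting over the whole box and using \eqref{stats} bounds the variance of the number of lines through a location. This gives $i(M',E')=|M'||E'|+O(r^{-1/2})$ for any subsets.

Deleting lines lowers $\Psi$, which gives the first part of \eqref{c1}. Since $i(M,E)\ge\lambda\max(|M|,|E|)$, the second follows from \eqref{c3}. Finally $\Psi(M',E')+\Psi(M'',E'')\le\Psi(M,E)$ by minimality, and this gives \eqref{c2}.
\end{proof}

Put $\kappa_0=r^{-2k_0}$, and let $K$ be a large constant multiple of $1/\kappa_0$.

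\begin{proposition}\label{prop}
There is $c>0$, independent of $N$ and $j$, with the following property. For any probability distribution on clusters of level $j\ge k_1$, there is a set of at most $K\ell Q$ labels which, with probability at least $c^j$, contains the labels of half of the lines of $M$.
\end{proposition}
\begin{proof}
For $j=k_1$ there are boundedly many possible sets of labels. Let $j>k_1$. Choose in each cluster a cluster of level $j-1$, condition on the position of its sub-box, and apply the inductive hypothesis. A label in the sub-box comes from at most $r$ labels in the box. So, after conditioning on an event of probability at least $r^{-2}c^{j-1}$, there is a fixed set $\mathcal T_0$ of at most $K\ell Q$ labels that accounts for at least $\lambda^2\ell Q/(4r)$ lines of $M$.

{\bf Removing correlations.}
Let $x_P$ be the number of lines of the box with label $P$, and let $\nu=\E x$. By \eqref{stats}, $\|x\|_1$ and $\|x\|_2^2$ are always $O(\ell Q)$. Suppose that the covariance matrix of $x$ has an eigenvalue larger than $\varepsilon\ell Q$. Split according to the sign of the corresponding coordinate of $x-\nu$. Both events have probability $\gg_\varepsilon1$, and on one of them $\|\nu\|_2^2$ grows by $\gg_\varepsilon\ell Q$. This can be repeated only boundedly often. After conditioning on an event of probability $\gg_\varepsilon1$, we therefore have
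\begin{equation}\label{cov}
\sum_{P,P'}\Cov(x_P,x_{P'})^2\ll\varepsilon\ell^2Q^2 .
\end{equation}
We take $\varepsilon$ small in terms of $k_1$ and $r$.

Call a line {\em light} if its label has $\nu<\kappa_0$. There are at most $K\ell Q$ labels with $\nu\ge\kappa_0$. So it suffices to show that, with probability at least $\frac12$, at most half of $M$ is light. Put
\[
\kappa_1=\min\big(\kappa_0,\lambda^2/(80Kr)\big),\qquad \kappa_2=\min\big(\eta,\lambda^3/(16r)\big).
\]
Let $M'$ be the set of lines of $M$ with $\nu\ge\kappa_1$. Let $E'$ be the set of locations of $E$ that have at least $\kappa_2\ell$ marked lines from $M'$. Call $b\in E'$ {\em faulty} if at least $\eta\ell$ of its marked lines are light.

{\bf The expected proportion of faulty locations is at most $\eta$.}
Identify each box with $(\Z/Q\Z)^2$. For $k\in\{k_0,k_1\}$, let $f_{k,\gamma}(b)$ be the sum of $\nu_P$ over the labels through $b$ with cell $\gamma$ and $\nu_P<r^{-2k}$. Put $U_k=\sum_\gamma f_{k,\gamma}^2$. We have $0\le A_kf_{k,\gamma}\le\E A_kX_\gamma$, which is controlled by \eqref{stats}. The function $f_{k,\gamma}-A_kf_{k,\gamma}$ has frequencies $h(n^d,1)$ with $r^i\,\|\,h$ for some $i<k$. By Parseval's identity, those with a given $i$ contribute at most $(Qr^i)^{-1}$ times the sum of the squared masses of the classes of labels modulo $Q/r^i$. Each such mass is at most $r^{2i-2k}$. Hence the mean of $U_k$ over $b$ is $O(1+\ell r^{-k})$.

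Let $W(b)$ be the sum of $|\Cov(x_P,x_{P'})|$ over the labels $P,P'$ through $b$ with $\nu_P,\nu_{P'}\ge r^{-2k_1}$. Pairs whose directions agree modulo $r^{k_1}$ contribute $O(\ell)$ to its mean, by \eqref{stats}. Other pairs meet fewer than $r^{k_1}$ times, so they contribute $O(r^{3k_1}\ell^2\varepsilon^{1/2})=O(\ell)$ by \eqref{cov}. Finally let $V(b)$ be the expected number of points at $b$, counted only when $b$ is irregular. Its mean is $O(\ell\sqrt{\kappa'})$.

Thus, outside a proportion $\eta/2$ of the $b$,
\[
U_{k_0}(b)\le\eta^2\ell/16,\qquad U_{k_1}(b)\ll_\eta1,\qquad W(b)\ll_\eta\ell,\qquad V(b)\ll_\eta\ell\sqrt{\kappa'} .
\]
Fix such a $b$ and a list $\Lambda$. The expected number of lines through $b$ in $\Lambda$ with $\nu<r^{-2k}$ is at most $\sqrt{\ell U_k(b)}$. Apply Markov's inequality to the lines with $\nu<r^{-2k_1}$, and Chebyshev's to the other light lines. It follows that $\Lambda$ contains $\eta\ell$ light lines through $b$ with probability $O_\eta(\ell^{-1/2})$.

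Now suppose that $\Lambda$ is the list chosen at $b$ for some cluster with $b\in E'$. Then it contains at least $\kappa_2\ell/2$ distinct labels through $b$ with $\nu\ge\kappa_1$. So the expected number of points at $b$ in $\Lambda$ is at least $\kappa_1\kappa_2\ell/2$. By the bound for $V(b)$, with probability at least $\kappa'$ the location $b$ is regular and has $\kappa'\ell$ points in $\Lambda$. By the definition of regularity there are at most $\ell^{1/5}/\kappa'$ such lists. Hence $b$ is faulty with probability $O_\eta(\ell^{-3/10}/\kappa')\le\eta/2$, and the claim follows.

{\bf Conclusion.}
The expected number of lines with label in $\mathcal T_0$ and $\nu<\kappa_1$ is at most $\kappa_1K\ell Q$. So, with probability at least $\frac45$, we have $|M'|\ge\lambda^2/(8r)$ and the proportion of faulty locations is at most $10\eta$. Assume both, and put $M''=M\setminus M'$, $E''=E\setminus E'$.

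We have $e(M',E'')\le\kappa_2$, so $e(M',E')\ge\lambda|M'|/2$ by \eqref{c1}. Then \eqref{c3} gives $|E'|\gg\lambda^3$, independently of $r$. Let $M_0\supset M''$ be the set of light lines of $M$. Then $e(M_0,E')\le71\eta$. Now \eqref{c2} shows that $|M''|\ll_\lambda\eta+r^{-1/2}$. Hence $|M'|\ge\lambda^2/4$, and \eqref{c2} gives the same bound for $|E''|$. Therefore
\[
\lambda|M_0|\le e(M_0,E)\le71\eta+7|E''|\le\lambda^3/4,
\]
and $|M_0|\le|M|/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
If (1) fails, then by Lemma \ref{gaps} we are in the situation above. In a typical box of level $j$ take all the lines and all the good locations, and in an atypical box take the empty pair. For a uniform base point $\theta$, the mean of $\Psi$ is at least $\kappa^2/4-O(\lambda)$, while $\Psi\le7$. So the box contains a cluster for a set of $\theta$ of measure $\gg1$. Intersect this set with $\Theta_0$, and apply Proposition \ref{prop}. Since $\|x\|_2^2\ll\ell Q$, half of $M$ carries $\gg_\lambda\ell Q$ distinct labels. Let $\mathcal T$ consist of the classes $(n,m)$, with $r\nmid n$, for which $(n^d,m)$ occurs in one of the chosen labels. Then (2) holds with a large enough $C$.
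\end{proof}

\section{A consequence of Vojta's conjecture}\label{svojta}

We assume the following case of \cite[Conjecture 3.4.3]{V87}.

\begin{conjecture}[Vojta]\label{vojta}
Let $X$ be a smooth projective variety over $\Q$, with canonical divisor $K_X$. Let $D$ be a simple normal crossings divisor, $\lambda_D$ its Weil function at the real place, and $A$ an ample divisor. For every $\varepsilon>0$,
\[
\lambda_D(P)+h_{K_X}(P)\le\varepsilon h_A(P)+O(1)
\]
for all $P\in X(\Q)$ outside a proper Zariski closed subset.
\end{conjecture}

Let $W$ be an irreducible variety of dimension $w\ge1$ over $\Q$. Let $x_1,\dots,x_b$ and $f_1,\dots,f_w$ be rational functions on it, where the $x_i$ have transcendence degree $w$. At a general rational point $P$, let $e_P$ be the generator of $\bigwedge^wT_PW$, unique up to sign, for which the numbers $dx_{i_1}\wedge\dots\wedge dx_{i_w}(e_P)$ are coprime integers. Write $\den$ for the denominator of a rational number, and put
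\[
\mathcal R(P)=\frac{|df_1\wedge\dots\wedge df_w(e_P)|}{\prod_i\den(x_i(P))^2\prod_j\max(1,|f_j(P)|)} .
\]

\begin{lemma}\label{fixed}
For fixed data, $\mathcal R(P)\ll_\varepsilon H(P)^\varepsilon$ outside a proper closed subset of $W$, where $H$ is the exponential height.
\end{lemma}
\begin{proof}
We may assume that $\omega_0=\bigwedge_j df_j/f_j$ is not zero. Take a smooth projective model $X$ on which all $x_i$ and $f_j$ are morphisms to $\mathbf P^1$, and the zeros and poles of the $f_j$ lie in a simple normal crossings divisor $D$. Give $K_X$ an adelic metric. The form $\omega_0$ is a regular section of $K_X+D$, so $\log\|\omega_0\|_\infty\le\lambda_D+O(1)$.

Each form $dx_{i_1}\wedge\dots\wedge dx_{i_w}$ is a regular section of $K_X+2\sum x_i^*(\infty)$. For a prime $p$, choose one whose value on $e_P$ is a $p$-adic unit. This gives
\[
\|\omega_0\|_p\le C_p|\omega_0(e_P)|_p\prod_i\max(1,|x_i(P)|_p)^2,
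\]
with $C_p=1$ for almost all $p$. Since $h_{K_X}(P)=-\sum_v\log\|\omega_0\|_v$, the product formula yields $\log\mathcal R(P)\le\lambda_D(P)+h_{K_X}(P)+O(1)$.
\end{proof}

We need to let the variety move. Fix a nonprincipal ultrafilter on the values of $N$. Objects may depend on $N$, and statements are meant to hold for almost all $N$ in the sense of the ultrafilter. Let $W$ have bounded degree in a fixed affine space. A set $A\subset W(\Q)$ is {\em generic} if it lies in no proper closed subset of $W$ of bounded degree. A finite union of non-generic sets is non-generic.

Suppose that $W$ has a generic set of points of height $N^{O(1)}$. Its ideal is generated by the polynomials of some bounded degree that vanish on this set. By Cramer's rule, it then has generators of height $N^{O(1)}$.

\begin{proposition}\label{moving}
Let $W$ have bounded degree, and let the $x_i,f_j$ have bounded degree and height $N^{O(1)}$. Then for every $\varepsilon>0$, no generic set of points of height $N^{O(1)}$ satisfies $\mathcal R(P)>N^\varepsilon$ throughout.
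\end{proposition}
\begin{proof}
Let $A$ be such a set, and work in the ultrapower of $\Q$. Let $\tau$ be the tuple of coefficients of the equations of $W$ and of the functions. Let $\tau_1,\dots,\tau_c$ be a transcendence basis taken from it. By saturation, for any $k$ we can choose $P_1,\dots,P_k\in A$ which form a generic point of $W^k$ over $\Q(\tau)$.

Let $X$ be the locus of $\mathbf P=(\tau,P_1,\dots,P_k)$ over $\Q$. It is a fixed variety of dimension $c+kw$, and $\mathbf P$ lies in no proper closed subset of it. Apply Lemma \ref{fixed} to $X$. As functions $x$ take the $\tau_l$ and all the $x_i(P_\nu)$, and as functions $f$ take the $\tau_l$ and all the $f_j(P_\nu)$.

Write $e_{\mathbf P}=\tilde e\wedge e_{P_1}\wedge\dots\wedge e_{P_k}$. The minors that involve every $d\tau_l$ show that $d\tau_1\wedge\dots\wedge d\tau_c(\tilde e)$ is a nonzero integer. Hence
\[
\mathcal R(\mathbf P)\ge N^{-O(1)}\prod_\nu\mathcal R(P_\nu)\ge N^{k\varepsilon-O(1)},
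\]
with $O(1)$ independent of $k$. But Lemma \ref{fixed} gives $\mathcal R(\mathbf P)\ll_kN$. This is impossible for large $k$.
\end{proof}

\section{A convergence theorem}\label{sconv}

We now assume Conjecture \ref{vojta} together with alternative (2) of Theorem \ref{inverse}, and derive a contradiction. Fix an integer $s$ with $s^2/9>C+3$. Then take $\eta>0$ small in terms of $s$, and $\epsilon>0$ smaller still. Choose powers $Q,q,\rho,M$ of $r$ with
\[
Q=q^2\rho,\qquad Q\asymp N^\epsilon,\qquad\rho\asymp Q^\eta,\qquad M^s\asymp Q^{1/3},
\]
and put $H=N/\sqrt Q$. We call a quantity {\em small} if it is at most $\rho^{O_s(1)}$.

Let $P=(n,m)\in\mathcal P(\theta)$. Put $p(h)=Q\alpha\big((n+qh)^d-n^d\big)/q$ and
\[
T_P(h,k)=\big(h/H,\ H(k-p(h))\big).
\]
This map has Jacobian one. If $(n+qh,m+qk)\in\mathcal P(\theta)$, then $T_P(h,k)\ll\sqrt\rho$, and the map attached to that point differs from $T_P$ only by translations. Call $P$ {\em round} if the lattice $DT_P(0)\Z^2$ has no nonzero vector of maximum norm less than $\rho^{-1/10}$. This depends only on $\beta=p'(0)=Qdn^{d-1}\alpha$ modulo one, and it fails with probability $O(\rho^{-1/5})$.

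Let $\mathcal N$ be the group of $s$-jets of area-preserving maps of $(\R^2,0)$ that are tangent to the identity. It is a simply connected nilpotent Lie group, and the jets with integer coefficients form a lattice $\mathcal N(\Z)$. Its Lie algebra consists of the Hamiltonian fields of polynomials with terms of degrees $3,\dots,s+1$. The Poisson brackets of cubic forms with forms of degree $j$ span the forms of degree $j+1$, by irreducibility under $SL_2$. So the abelianization of $\mathcal N$ is given by the quadratic part of the jet. Fix a bounded fundamental domain $\mathcal F$ for $\mathcal N/\mathcal N(\Z)$.

Let $P$ be round, and write $\beta=\beta_0+l$ with $l\in\Z$ and $0\le\beta_0<1$. There is $\sigma_0\in SL_2(\Z)$, depending only on $\beta_0$, such that $\sigma_1=\left(\begin{smallmatrix}1&0\\ l&1\end{smallmatrix}\right)\sigma_0$ satisfies $DT_P(0)\sigma_1\ll\rho^{1/10}$. Write $T_P=DT_P(0)\circ U$, where $U(h,k)=(h,k-p(h)+\beta h)$. Let $\nu_P\in\mathcal N(\Z)$ be defined by $\sigma_1^{-1}U\sigma_1\nu_P\in\mathcal F$. Put $\sigma_P=\sigma_1\nu_P$. Then $T_P\sigma_P$ and its inverse have small coefficients.

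\begin{lemma}\label{jets}
Let $N$ be large. Suppose that $\gg Q$ classes modulo $Q$ contain round points of both $\mathcal P(\theta)$ and $\mathcal P(\theta')$. Then there are round points $P\in\mathcal P(\theta)$ and $P'\in\mathcal P(\theta')$ such that $\nu_{P'}\bmod M^s$ lies in a set of at most $Q$ residues determined by $\sigma_P$.
\end{lemma}
\begin{proof}
We argue along an ultrafilter on a sequence of supposed counterexamples. Choose one pair of round points in each common class. Some class modulo $q$ contains $\gg\rho$ of these pairs. Take one of them as origin, and use coordinates $(h,k)$ and $(h',k')$ as above. Then
\[
(h',k')=(h,k)+q\rho\,(z_1,z_2),\qquad z_1,z_2\in\Z .
\]
Let $T,T'$ be the maps attached to the origin. Put $(f_1,f_2)=T(h,k)$ and $(f_3,f_4)=T'(h',k')$. These are $O(\sqrt\rho)$ at our pairs. We replace their coefficients by rational approximations of height $N^{O(1)}$, close enough not to affect any bound below.

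{\bf No curve contains many of the points.}
Suppose that a plane curve of bounded degree contains $\gg\rho$ of the points $(h,k)$. We may take it irreducible, and smooth at these points. By roundness, its primitive tangent vector $e$ has $|df_i(e)|\gg\rho^{-1/10}$ at half of them, for one $i\in\{1,2\}$. At $\gg\rho^{1/4}$ of these, $f_i$ lies within $\rho^{-1/4}$ of one of its values $b$. They form a generic set. Proposition \ref{moving} with $f=\lfloor\rho^{1/4}\rfloor(f_i-b)$ gives a contradiction. The same holds for $(h',k')$.

{\bf The pairs lie on a surface.}
Let $W$ be an irreducible variety of bounded degree, in the coordinates $x=(h,k,z_1,z_2)$, that contains a positive proportion of the pairs and has least dimension $w$. The pairs on $W$ form a generic set. By the last paragraph, both projections of $W$ to the plane are dominant. Any bounded number of applications of Proposition \ref{moving} hold simultaneously at some pair. We work at such a pair $(P,P')$.

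Suppose that $w\ge3$. In the coordinates $(h,k,h',k')$, the vector $e$ is $q\rho$ times a nonzero integral vector. By roundness, some $w$ of the $f_j$ then satisfy $|\bigwedge df_j(e)|\gg q$. But Proposition \ref{moving} bounds this by $\rho^3$. So $w=2$, and near our pair $W$ is the graph of a map
\[
\gamma=\mathrm{id}+q\rho\,(z_1,z_2)
\]
with nonzero Jacobian.

{\bf The derivatives of $\gamma$.}
Adjoin a function $z$ to the list $x$. Then $e=\Delta\,\partial_h\wedge\partial_k$, where the integer $\Delta$ is a common denominator of $\partial_hz$ and $\partial_kz$. Since $df_1\wedge df_2=dh\wedge dk$, Proposition \ref{moving} gives $|\Delta|\le\rho^2\den(z)^2$. By induction, the derivatives of $z_1,z_2$ of order at most $s$ have small denominators. In particular the reciprocal of the Jacobian of $\gamma$ is small.

Next apply the proposition to the pairs $(f_1,f)$ and $(f_2,f)$. It gives $|\partial f/\partial f_i|\le\rho\max(1,|f|)$ for $i=1,2$. By induction, the derivatives of $f_3,f_4$ with respect to $f_1,f_2$ of order at most $s$ are small.

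Now centre all the maps at $(P,P')$ and pass to $s$-jets. We have shown that $T_{P'}\gamma T_P^{-1}$ has small coefficients. So $\psi=\sigma_{P'}^{-1}\gamma\sigma_P$ has small coefficients and small denominators. Thus it belongs to a fixed set of $\rho^{O_s(1)}\le Q$ jets. Moreover $\gamma\equiv\mathrm{id}\pmod{M^s}$ over the $r$-adic integers, because $q\rho\ge Q^{1/2}$. Hence $\sigma_{P'}\equiv\sigma_P\psi^{-1}\pmod{M^s}$, and this determines $\nu_{P'}$ modulo $M^s$.
\end{proof}

We recall the theorem of Green and Tao \cite[Theorem 2.9]{GT12}, for our fixed nilmanifold. Let $g(l)=a^lg_0$ and $0<\delta<\frac12$. Either the mean of every Lipschitz function over the points $g(l)\mathcal N(\Z)$, $0\le l<T$, is within $\delta$ times its Lipschitz norm of its integral, or there is a nontrivial horizontal character $\chi$ of size $\delta^{-O(1)}$ with $\|\chi(a)\|_{\R/\Z}\le\delta^{-O(1)}/T$. The next lemma is the only place where $d\ge2$ is essential.

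\begin{lemma}\label{equi}
Let $\nu_0\in\mathcal N(\Z)$. For $\alpha$ uniform in $[0,1]$ and $n$ uniform in $\{1,\dots,N\}$, the probability that $P$ is round and $\nu_P\equiv\nu_0\pmod{M^s}$ is $O(Q^{-s^2/9}+N^{-1/2})$.
\end{lemma}
\begin{proof}
Let $\mathsf d$ be the automorphism of $\mathcal N$ that divides the coefficients of degree $j$ by $M^{j-1}$. It multiplies Haar measure by $M^{-\Sigma}$, where $\Sigma=\sum_{j=2}^s(j-1)(j+2)\ge s^3/3$. Put $g=\mathsf d(\sigma_1^{-1}U\sigma_1)$. If $\nu_P\equiv\nu_0$, then $\mathsf d(\nu_P\nu_0^{-1})$ is integral. So $g\mathcal N(\Z)$ lies in the image of $\mathsf d(\mathcal F\nu_0^{-1})$. The indicator of this set has a majorant with integral $O(M^{-\Sigma})=O(Q^{-s^2/9})$ and Lipschitz norm $Q^{O_s(1)}$.

The variables $n$ and $\beta_0$ are independent. Given both, $l$ is uniform on $0\le l<T=Qdn^{d-1}$. Since $U$ commutes with linear vertical shears, $g=\mathsf d(\sigma_0^{-1}U\sigma_0)$, and this has the form $a^lg_0$. If $(A,B)$ is the first row of $\sigma_0$, the quadratic part of $a$ is
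\[
(X,Y)\longmapsto\frac{(d-1)q}{2nM}\,(AX+BY)^2\,(B,-A).
\]
Cubes of linear forms span the cubic forms. So a nontrivial horizontal character takes the value $qF(A,B)/(bnM)$ on $a$, where $b$ is a fixed integer and $F$ is a nonzero integral cubic form. By the theorem of Green and Tao, the required bound holds conditionally on $n$ and $\beta_0$, unless
\[
n\mid qF(A,B)-e
\]
for some such $F$ and some integer $e$, both of size $Q^{O_s(1)}$.

Fix $F$ and $e$. If $qF(A,B)\ne e$, the divisor bound leaves $N^{o(1)}$ values of $n$. The equation $qF(A,B)=e$ has $O(H\rho^{1/10})$ solutions in the range $A,B\ll H\rho^{1/10}$. Each confines $\beta_0$ to an interval of length $O(\rho^{1/5}H^{-2})$ modulo one. So the exceptional probability is $Q^{O_s(1)}N^{-1+o(1)}$, which is $O(N^{-1/2})$ for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Theta_0$ be the set of $\theta$ for which $\mathcal P(\theta)$ has at most $4C^2Q$ points, and at most $Q/(2C)$ points that are not round. For large $N$ its measure is at least $1-1/C$. Take $\Theta$ and $\mathcal T$ from Theorem \ref{inverse}. For each $\theta\in\Theta$, the round points meet at least $Q/(2C)$ classes of $\mathcal T$. By the Cauchy--Schwarz inequality, there is $\theta\in\Theta$ such that the hypothesis of Lemma \ref{jets} holds for a set of $\theta'$ of measure $\gg Q^{-C}$.

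Each such $\theta'$ has a round point $P'$ with $\nu_{P'}\bmod M^s$ in a set of $O(Q^2)$ residues depending only on $\theta$. Given $\alpha'$ and $n$, the probability over $t'$ that $n$ yields a point of $\mathcal P(\theta')$ is $2CQ/N$. By Lemma \ref{equi},
\[
Q^{-C}\ll Q^3\big(Q^{-s^2/9}+N^{-1/2}\big).
\]
This is false for large $N$. So alternative (1) of Theorem \ref{inverse} holds. The statement about subsequences follows by a diagonal argument over $d$, $k$ and rational $\mathbf s$, and by monotonicity in $\mathbf s$.
\end{proof}

\end{document}
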